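\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{Generic blow up sets of flat $\PSL(2,\R)$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\Z/2$ harmonic 1-forms which arise as limits of flat connections on a three-manifold come from actions of the fundamental group on $\R$-trees.
On a rational homology sphere we prove that, for each such action and an open dense set of smooth metrics, the zero set consists of a finite four-valent graph and finitely many non-degenerate points.
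The vertices cannot be avoided: there is a homology sphere on which, for every metric, Seiberg--Witten monopoles with two spinors blow up along a set contained in no link.
\end{abstract}

\section{Introduction}

Solutions of many gauge-theoretic equations can diverge because a spinor or a Higgs field becomes large.
After rescaling they converge away from a closed set of codimension two, and to compactify the moduli space one has to understand this set.
This paper describes it for a generic metric in the case of flat connections on three-manifolds.

Let $M$ be a closed oriented Riemannian three-manifold.
Haydys and Walpuski~\cite{HW} proved that a divergent sequence of solutions of the Seiberg--Witten equations with two spinors has a subsequence converging, after rescaling, away from a closed set $Z$, the \emph{blow up set}.
Haydys~\cite{H} observed that if the twisting bundle is the spinor bundle with its Levi-Civita connection, then the solutions correspond to flat stable $\PSL(2,\R)$-connections, and $Z$ is the zero set of a $\Z/2$ harmonic 1-form in the sense of Taubes~\cite{T1}.
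He showed that if $M$ is a homology sphere and $Z$ is a link, then the Alexander polynomial of the branching sublink vanishes at $-1$.
He also raised the possibility that $Z$ becomes a link after a perturbation of the metric.

Limits of flat connections have the following description.
Assume that $b_1(M)=0$ and that $\pi_1(M)$ acts isometrically on an $\R$-tree $T$ with no global fixed point.
For each metric $g$ there is an equivariant harmonic map $u_g\colon\widetilde M\to T$~\cite{KS2}, which is unique by Lemma~\ref{L:diff} below.
Its differential is a $\Z/2$ harmonic 1-form on $M$~\cite{HWZ}, whose zero set is denoted by $Z(g)$.
Given a divergent sequence of irreducible flat stable $\SL(2,\C)$-connections, the translation lengths of the holonomies converge projectively along a subsequence to those of such an action.
The limit in the sense of Taubes is then a multiple of $du_g$~\cite{DDW,HWZ}.
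In particular, on an integral homology sphere each blow up set of a sequence of irreducible flat $\PSL(2,\R)$-connections is $Z(g)$ for some $T$.

A zero of $du_g$ is \emph{ordinary} if $u_g$ maps a neighbourhood of it into a geodesic.
It is then a critical point of a harmonic function, and it is \emph{non-degenerate} if the Hessian is.
Let $Y$ be the map from $\C\times\R$ to a tripod with $|Y|=|\Re z^{3/2}|$ which sends the three sectors to the three legs.

\begin{thm}\label{T:main}
Let $b_1(M)=0$ and let $\pi_1(M)$ act on an $\R$-tree with no global fixed point.
For a $C^\infty$-open and dense set of metrics $g$, the set $Z(g)$ is the disjoint union of finitely many non-degenerate ordinary zeros and a finite embedded graph $\Sigma$, possibly with circle components, such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item Away from its vertices $\Sigma$ is a $C^{1,\alpha}$ curve. At each point of this curve the tangent cone of $u_g$ is $Y$, up to rotation and scale.
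\item Each vertex is the end point of exactly four $C^1$ arcs with distinct tangent directions. The tangent cone at a vertex has degree in $(\frac32,2)$ and divides $\R^3$ into four chambers.
\end{enumerate}
\end{thm}

Thus, as in a soap film~\cite{Tay}, three walls meet along an edge and four edges meet at a vertex.
By Baire's theorem the conclusion holds for a generic metric and any countable collection of actions at once, for example the trees dual to all essential surfaces.
If $M$ is a homology sphere whose $\SL(2,\C)$ character variety has dimension at most one, then there are only finitely many limiting actions, and the theorem describes \emph{every} blow up set.

In general the vertices are forced by the topology.
Write $\|M\|$ for the simplicial volume.

\begin{thm}\label{T:vertex}
Suppose in addition that $T$ is simplicial with amenable edge stabilizers and that $\|M\|>0$.
Then there is no metric for which $Z(g)$ is contained in a $C^1$ link.
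In particular, the graph in Theorem~\ref{T:main} has a vertex.
\end{thm}

\begin{cor}\label{C:example}
Let $M$ be the connected sum of two copies of the $\frac12$-surgery on the figure-eight knot.
For every metric on this homology sphere there is a sequence of Seiberg--Witten monopoles with two spinors, twisted by the Levi-Civita connection, whose blow up set is contained in no link.
\end{cor}

The proofs are in Section~\ref{S:blowup}.
Theorem~\ref{T:main} concerns a fixed action, and it says nothing about $\Z/2$ harmonic forms or spinors which do not come from a tree.
Also, the walls at a vertex meet the unit sphere in one of the two bridgeless connected cubic graphs with four vertices.
The tetrahedral graph is realized by the cone of Taubes and Wu~\cite{TW}; we do not know whether the other one occurs.

For an arbitrary metric $Z$ is rectifiable and has finite length~\cite{T2,Zh}; see also~\cite{LPZ} on the regularity of branching loci.
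Ognibene and Velichkov~\cite{OV} proved regularity near the points modelled on $Y$ for Euclidean domains.
Chen~\cite{Ch} studied perturbations of forms whose branching set is already smooth and non-degenerate.
Chen, He and Yan~\cite{CHY,CH} construct and desingularize $\Z/2$ harmonic 1-forms by surgery, choosing a new metric to fit the form.
In Theorem~\ref{T:main} nothing is assumed about the initial zero set, and the perturbation is small in $C^\infty$.

\medskip

The key step is to show that a cone of degree at least two has more unstable directions than can be absorbed by moving its apex, see Proposition~\ref{P:cones}.
A covering argument then removes the corresponding points for almost every metric.
The latter follows the pattern of the generic regularity theorems for obstacle problems~\cite{FRS,FR}, with the three-annulus method of Simon~\cite{Si} in place of a monotone family of solutions.
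It requires the tangent cone to be unique, which is proved in Section~\ref{S:convergence} by combining Simon's finite-dimensional reduction with an argument of Kurdyka~\cite{Ku}.

\section{Basic constructions}

Replacing $T$ by the closure of its minimal invariant subtree, we may assume that it is complete and separable.
It then has only countably many branch points.
A \emph{star} is a finite union of half-lines, its legs, glued at their origins, and $|\cdot|$ is the distance to its centre.
We write $\|f\|_r$ for the root mean square of $f$ over a ball of radius $r$, and $\Delta=\operatorname{div}\nabla$.

We use the following known facts about harmonic maps to trees.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} \cite{KS1,KS2} The geodesic interpolation $\psi_t$ between two maps satisfies
\[
E(\psi_t)\le(1-t)E(\psi_0)+tE(\psi_1)-t(1-t)\int|\nabla d(\psi_0,\psi_1)|^2 .
\]
Harmonic maps obey interior Lipschitz bounds.
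The squared distance between two of them is subharmonic, and so is the squared distance to a closed subtree.
A sequence with bounded energy, for converging metrics and varying trees, subconverges locally uniformly and in energy to a harmonic map into an ultralimit of the trees.

\item\label{H2} \cite{GS} Put $N(r)=r\int_{B_r(x)}|\nabla u|^2\big/\int_{\partial B_r(x)}d(u,u(x))^2$.
Then $e^{cr^2}N(r)$ is non-decreasing, with $c=0$ in flat space, where $N$ is constant only if $u$ is homogeneous about $x$.
The limit $\ord(u,x)=N(0+)\ge1$ is upper semicontinuous in $(u,x)$.
Normalized rescalings of $u$ at $x$ subconverge to homogeneous harmonic maps of degree $\ord(u,x)$, the \emph{tangent cones}.

\item\label{H3} \cite{GS,Sun} A neighbourhood of any point $x$ is mapped into a star centred at $u(x)$.
If $\ord(u,x)=1$, then near $x$ the map is a harmonic function into a geodesic, with non-zero gradient.
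Thus $Z=\{\ord>1\}$, and a zero at which $u$ is not a branch point of $T$ is ordinary.

\item\label{H4} \cite{CTV,TT} Let $r^\Theta\varphi$ be a harmonic map from a conical open subset of $\R^3$ to a star.
Then $\varphi^{-1}(0)$ is a locally finite graph, possibly with circle components, and the two sides of each edge are mapped to different legs.
At a vertex of valence $m\ge3$ the map is modelled on $\Re z^{m/2}$ and has order $m/2$.

\item\label{H5} \cite{HWZ,Zh} The set $Z$ has locally finite length, hence zero capacity.
\end{enumerate}
By \ref{H3} and \ref{H4}, the order is either $1$ or at least $\frac32$.

On the complement of $Z$ the form $du$ is defined up to sign, so it takes values in a flat Euclidean line bundle $\cI$.
Let $H^1(U;\cI)$ be the space of sections $w$ over $U\setminus Z$ with $w,\nabla w\in L^2$.
By \ref{H5} we have $|w|\in H^1(U)$, the embedding into $L^2$ is compact, and a section which is harmonic off $Z$ is locally in $H^1$ if and only if it is locally bounded.
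A \emph{harmonic section} always means one with these properties.

\begin{lem}\label{L:lin}
Let $u_k,u_k'\colon B\to T_k$ be harmonic for metrics $g_k\to g$, and let both sequences converge to the same non-constant map $u$.
If $\|d(u_k,u_k')\|_{L^2(B)}\le\delta_k\to0$, then along a subsequence $d(u_k,u_k')/\delta_k\to|w|$ in $L^2_{loc}$ for a harmonic section $w$ of $\cI$.
\end{lem}
\begin{proof}
Near a point of $B\setminus Z$, both $u_k$ and $u_k'$ are eventually harmonic functions into geodesics, with gradients bounded away from zero.
Two uniformly close geodesics in a tree coincide away from their ends.
Hence the difference $u_k'-u_k$ is locally a harmonic function, whose sign is fixed by a choice of sign of $du$.
It is therefore a section of $\cI$.
By \ref{H1} its quotient by $\delta_k$ is locally bounded in all of $B$.
So the quotient subconverges smoothly off $Z$, and in $L^2_{loc}(B)$.
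\end{proof}

Let $\tau$ be a symmetric tensor supported in $M\setminus Z(g)$ and write $u=u_g$.
The \emph{Jacobi field} $w_\tau\in H^1(M;\cI)$ is defined by
\begin{equation}\label{E:jacobi}
\int\langle\nabla w_\tau,\nabla\zeta\rangle=\int\big\langle \tau(du)-\tfrac12(\tr\tau)\,du,\ \nabla\zeta\big\rangle\qquad\text{for all }\zeta\in H^1(M;\cI).
\end{equation}
It exists and is unique by part (i) of the next lemma.

\begin{lem}\label{L:diff}
\begin{enumerate}[label=(\roman*)]
\item The bundle $\cI$ is non-trivial. The map $u_g$ is unique and depends continuously on $g$.
\item If $\tau\to0$ in a finite-dimensional space of tensors supported in $M\setminus Z(g)$, then $d(u_{g+\tau},u_g)=|w_\tau|+o(|\tau|)$ in $L^2(M)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\cI$ were trivial, $du$ would extend across $Z$ to a non-zero harmonic 1-form, contradicting $b_1(M)=0$.

The points of $T$ whose displacement under a finite generating set is at most a given constant form a bounded set.
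Indeed, some element of $\pi_1(M)$ is hyperbolic, and this set lies within bounded distance of its axis.
If it were unbounded, an end of the axis would be fixed, and its Busemann function would give a non-zero homomorphism $\pi_1(M)\to\R$.

Now let $u_k$ be harmonic for $g_k\to g$.
Then $d(u_k,u)$ is bounded.
Its gradient tends to zero by \ref{H1}, since $(u_k)$ is a minimizing sequence for $g$.
So along a subsequence it tends to a constant $c$.
In the ultralimit of $T$ we obtain a second minimizer at constant distance $c$ from $u$, and the interpolations between the two are minimizers as well.
Applied to these, Lemma~\ref{L:lin} yields a section with $|w|\equiv c$.
Thus $c=0$, which proves (i).

For (ii), repeat the proof of Lemma~\ref{L:lin} with $\delta=\|d(u_{g+\tau},u_g)\|_{L^2}+|\tau|$.
The metrics agree near $Z$, and on the support of $\tau$ the difference solves a linear equation with right hand side $O(|\tau|)$.
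Hence each limit solves~\eqref{E:jacobi} with $\lim\tau/\delta$ in place of $\tau$.
This tensor is non-zero, as otherwise the limit would be a non-zero parallel section.
The claim follows.
\end{proof}

\begin{lem}\label{L:runge}
Let $x\in Z$ and let $D\subset M\setminus Z$ be a closed ball.
For small $r$, each harmonic section on $B_{2r}(x)$ is a limit in $L^2(B_r(x))$ of Jacobi fields $w_\tau$ with $\tau$ supported in $D$.
\end{lem}
\begin{proof}
Take $r$ so small that $B_{2r}(x)$ misses $D$ and a loop along which $\cI$ is non-trivial.
Let $f\in L^2(B_r(x))$ be orthogonal to all these Jacobi fields, and solve $-\Delta\zeta=f$ in $H^1(M;\cI)$.
In dimension three the map $\tau\mapsto\tau-\frac12(\tr\tau)g$ is invertible.
So $\tau(du)-\frac12(\tr\tau)du$ is an arbitrary 1-form supported in $D$, and~\eqref{E:jacobi} gives $\nabla\zeta=0$ there.
By unique continuation $\zeta$ is parallel, hence zero, on the connected set $M\setminus(Z\cup\bar B_r(x))$.
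Thus $\int fw=\int\langle\nabla\zeta,\nabla w\rangle=0$ for each harmonic section $w$ on $B_{2r}(x)$.
\end{proof}

\section{Cones and their exponents}

Let $C=r^\Theta\varphi$ be a non-constant homogeneous harmonic map from $\R^3$ to a star, with $\Theta>1$.
Let $P\subset S^2$ be the set of vertices of odd valence of the graph $\varphi^{-1}(0)$.
The bundle $\cI$ extends to $S^2\setminus P$ and has monodromy $-1$ about each point of $P$, so $|P|$ is even.

Write the eigenvalues of $-\Delta$ on $H^1(S^2;\cI)$ as $\lambda_j(\lambda_j+1)$, where $0\le\lambda_1\le\lambda_2\le\dots$.
We call the $\lambda_j$ the \emph{exponents} of $C$.
Each harmonic section on a ball about the origin is a sum of homogeneous ones of degrees $\lambda_j$.
The cone itself is such a section, of degree $\Theta$, and its partial derivatives are such sections, of degree $\Theta-1$.

\begin{lem}\label{L:four}
If $|P|\le2$, then $\lambda_1\le\frac12$ and $\lambda_3\ge1$. If $|P|=4$, then $\lambda_1<1$.
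\end{lem}
\begin{proof}
If $|P|\le2$, then $\cI$ is trivial on the complement of half of a great circle.
On this slit sphere the first Dirichlet exponent is $\frac12$, and the Neumann exponents are $0,\frac12,1,1,\dots$.
The first claim follows from the min-max principle.

Let $P=\{p_1,\dots,p_4\}$ and let $d_i$ be the chordal distance to $p_i$.
Put $X_i=\nabla\log d_i$ and $Q=d_1d_2d_3d_4$.
Away from $p_i$ we have $\Delta\log d_i=-\frac12$ and $|X_i|^2=d_i^{-2}-\frac14$.
The function $\frac12\log(d_1d_2/d_3d_4)$ is harmonic, and its conjugate $\vartheta$ has periods $\pm\pi$.
So $f=Q^{1/2}e^{i\vartheta}$ is an $H^1$ section of $\cI\otimes\C$, and
\[
|\nabla f|^2=\tfrac14Q\Big(\big|\textstyle\sum X_i\big|^2+|X_1+X_2-X_3-X_4|^2\Big).
\]
The sum of this over the three ways of splitting $P$ into pairs is $Q\big(\frac12|\sum X_i|^2+\sum|X_i|^2\big)$.
Since $\int Q|\sum X_i|^2=-\int Q\,\Delta\log Q=2\int Q$, we obtain
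\[
\lambda_1(\lambda_1+1)\le\frac13\sum_{i=1}^4\frac{\int Q\,d_i^{-2}}{\int Q}.
\]
The variable $y=d_i^2/4$ is uniformly distributed on $[0,1]$.
In a stereographic coordinate $z$ centred at $p_i$ we have $Q=y^{1/2}(1-y)^{3/2}|q(z)|$ for a non-constant polynomial $q$.
The mean of $|q|$ over a circle increases with its radius, whereas $1/y$ decreases.
By Chebyshev's inequality,
\[
\frac{\int Q\,d_i^{-2}}{\int Q}<\frac{\int_0^1y^{-1/2}(1-y)^{3/2}dy}{4\int_0^1y^{1/2}(1-y)^{3/2}dy}=\frac32 .
\]
Hence $\lambda_1(\lambda_1+1)<2$.
\end{proof}

The count of nodal domains in the next proof is in the spirit of the theory of spectral minimal partitions~\cite{HHT}.

\begin{prop}\label{P:cones}
\begin{enumerate}[label=(\roman*)]
\item If $\Theta<2$, then either $C$ is $Y$ up to rotation and scale, or $\Theta>\frac32$ and $\varphi^{-1}(0)$ is a connected graph with four trivalent vertices and four faces.
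\item If $\Theta\ge2$, then $\lambda_3\le\Theta-1$ and $\lambda_4<\Theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that the three partial derivatives of $C$ are linearly dependent.
Then $C$ is modelled on $\Re z^{m/2}$ with $m=2\Theta$, and $m=3$ gives $Y$.
For even $m\ge4$ the first four exponents are $0,1,1,1$, and for odd $m\ge5$ they are $\frac12,\frac12,\frac32,\frac32$.
So (ii) holds in these cases.

Otherwise $\Theta-1$ is an exponent of multiplicity at least three, and $\lambda_3\le\Theta-1$.
Suppose the graph has $F$ faces and $n$ components, and let $m_v$ be the valences of its vertices.
Euler's formula gives
\begin{equation}\label{E:euler}
|P|\le\sum_v(m_v-2)=2(F-1-n).
\end{equation}

Let $\Theta<2$.
Each ray has order at most $\Theta$, with equality only if $C$ is invariant along it.
So all vertices are trivalent.
Since $\lambda_3<1$, Lemma~\ref{L:four} gives $|P|\ge4$, and thus $\Theta>\frac32$.
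If $F\ge5$, some face has area at most $4\pi/5$, which is the area of the cap $\{x_3>3/5\}$.
This cap lies strictly inside a nodal domain of $3x_3^2-1$, so the Faber--Krahn inequality on the sphere~\cite{Sp} gives $\Theta>2$.
Hence $F\le4$, and~\eqref{E:euler} yields $|P|=F=4$ and $n=1$.

Let $\Theta\ge2$ and suppose that $\lambda_4\ge\Theta$.
Then $\lambda_1=\lambda_2=\lambda_3=\Theta-1$, and $\varphi$ is a fourth eigensection.
Courant's theorem gives $F\le4$, so $|P|\le4$ by~\eqref{E:euler}.
Lemma~\ref{L:four} now gives $\Theta-1=\lambda_1<1$, a contradiction.
\end{proof}

\section{Convergence to the cone}\label{S:convergence}

Below, ``definable'' refers to the o-minimal structure $\R_{\mathrm{an},\exp}$.
We use that derivatives of definable functions are definable, that definable choices exist, and that a bounded definable curve is piecewise $C^1$ and has finite length~\cite{DM}.

\begin{prop}\label{P:unique}
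The tangent cone of $u$ at any point is unique.
\end{prop}
\begin{proof}
Use normal coordinates at the point and put $r=e^{-s}$.
By \ref{H3} we may regard $u$ as a map into a fixed star, realized as the union of the coordinate half-axes in some $\R^k$.
Let $\Theta>1$ be the order and put $\Lambda=\Theta(\Theta+1)$.
Unmarked norms are those of $L^2(S^2)$.

Put $\varphi(s)=u(r\,\cdot)/\|u(r\,\cdot)\|$ and $\nu(s)=e^{cr^2}N(r)-\Theta$.
Keeping the remainder in the monotonicity formula, for large $c$ and $s$ we have
\begin{equation}\label{E:mono}
-\nu'\ge\|\partial_s\varphi\|^2+r^2,\qquad \partial_s\log\|u(r\,\cdot)\|=-\Theta+O(\nu),\qquad\nu\searrow0.
\end{equation}
Let $\varphi_0$ be a limit of $\varphi(j)$ along a sequence of integers.
We show that $\varphi(s)\to\varphi_0$.

\smallskip\noindent\emph{Step 1. A variational inequality.}
For a map to the star, or for a function, put $W(\psi)=\int_{S^2}|\nabla\psi|^2-\Lambda|\psi|^2$.
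Then $W(\varphi_0)=0$.
Along a geodesic in the star the function $|\cdot|^2$ is quadratic, so \ref{H1} gives
\[
W(\psi_t)\le(1-t)W(\psi_0)+tW(\psi_1)-t(1-t)W\big(d(\psi_0,\psi_1)\big).
\]
For a family $\psi(s)$, $s\in[0,1]$, the Euclidean energy of $r^\Theta\psi$ equals
\begin{equation}\label{E:cyl}
\int_0^1e^{-(2\Theta+1)s}\big(\|\partial_s\psi\|^2+W(\psi)\big)\,ds
\end{equation}
plus boundary terms.

Let $f$ be a fixed map on $S^2$, and interpolate from $\psi(s)$ towards $f$ with parameter $t(s)=t_0\sin\pi s$, where $t_0\le\frac12$.
With $d=d(\psi(s),f)$, the $s$-derivative of the interpolation is at most $|\partial_s\psi|+|t'|d$.
Suppose that $r^\Theta\psi$ has no more energy than this competitor, up to an error $\eta$.
Then
\begin{equation}\label{E:var}
\int_0^1e^{-(2\Theta+1)s}\,t\,\big[W(\psi)-W(f)+(1-t)W(d)\big]\,ds\le C(t_0\varepsilon\delta+t_0^2\delta^2)+\eta,
\end{equation}
where $\delta=\max_s\|d\|$ and $\varepsilon^2\ge\int\|\partial_s\psi\|^2ds$.
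Taking $\psi\equiv\varphi_0$ and letting $t_0\to0$, we get
\begin{equation}\label{E:lower}
W(f)\ge W\big(d(f,\varphi_0)\big)\qquad\text{for all }f.
\end{equation}

\smallskip\noindent\emph{Step 2. Reduction to finite dimensions.}
There are a compact subset $K$ of $\{\varphi_0\ne0\}$, finitely many smooth functions $\chi_i$ supported in its interior, and $\kappa>0$ such that the map $\Pi e=(\int\chi_ie)_i$ satisfies
\begin{equation}\label{E:coercive}
W(d)+\kappa|\Pi e|^2\ge\|d\|^2
\end{equation}
whenever $d\in H^1(S^2)$, $e\in H^1(K)$ and $|e|=d$ on $K$.
Otherwise we exhaust the faces, use a dense sequence of $\chi_i$, and let $\kappa\to\infty$.
By Rellich's theorem, normalized counterexamples then converge to a non-zero function orthogonal to all $\chi_i$.

Each face of $\varphi_0$ is mapped to one leg.
On that face, identify a map $\psi$ with the function equal to $|\psi|$ where $\psi$ lies in this leg and to $-|\psi|$ elsewhere.
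This defines $\Pi\psi$.
For $a$ near $\Pi\varphi_0$, let $f$ minimize
\[
J_a(\psi)=W(\psi)+4\kappa|\Pi\psi-a|^2 .
\]
By \eqref{E:lower} and~\eqref{E:coercive} a minimizer exists, has bounded energy, and tends to $\varphi_0$ in $L^2$ as $a\to\Pi\varphi_0$.

By~\eqref{E:cyl}, applied slice by slice, $r^\Theta f$ is harmonic away from the cone over $K$.
So $f\to\varphi_0$ locally uniformly off $K$.
On a neighbourhood of $K$ compactly contained in the faces, $J_a$ is a strictly convex quadratic functional of the signed function just defined.
Its minimizer with the boundary values of $f$ is uniformly close to $\varphi_0$, hence positive, and therefore equal to $f$.

Fix small disjoint round discs $D_l$ about the vertices of $\varphi_0$, disjoint from $K$.
For $a$ close to $\Pi\varphi_0$, all vertices of $f$ lie in the discs $\frac12D_l$ by \ref{H2}.
No face of $f$ fits inside $D_l$, since the disc is small.
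So the graph of $f$ in $D_l$ is a forest with a fixed number of leaves on $\partial D_l$, and it has a bounded number of vertices.
Let $P$ be the set of odd ones.
The line bundle of $\varphi_0$ outside the discs extends to a bundle $\cI_P$ on $S^2\setminus P$, and $f$ is a section of it satisfying
\[
(\Delta+\Lambda)f=\sum m_i\chi_i,\qquad m=4\kappa(y-a),\qquad y=\Pi f .
\]
In particular $W(f)=-\langle m,y\rangle$.

\smallskip\noindent\emph{Step 3. The reduced problem.}
Define a symmetric matrix $G(P)$ by
\begin{equation}\label{E:G}
\langle G(P)b,b\rangle=\max_{h\in H^1(S^2;\cI_P)}\Big(2\langle b,\Pi h\rangle-W(h)-\kappa|\Pi h|^2\Big).
\end{equation}
The maximum exists by~\eqref{E:coercive}.
It depends smoothly on $P$ while the points stay distinct, and it is definable by Lemma~\ref{L:definable}.
For $b=\kappa y-m$ it is attained at $h=f$.
Moreover, $W(f)$ is stationary under diffeomorphisms supported in the discs, because $f$ minimizes $J_a$.
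So $(P,y,m)$ belongs to the definable set $\mathcal Z$ given by
\[
y=G(P)b,\qquad\partial_P\langle G(P)b,b\rangle=0,\qquad|y|\le R,\qquad\text{where }b=\kappa y-m,
\]
for a fixed $R$.
Along a $C^1$ curve in $\mathcal Z$ we have $\langle y,b\rangle'=2\langle y,b'\rangle$, and therefore $\langle m,y\rangle'=2\langle m,y'\rangle$.

Let $\omega(t)\le Rt$ be the supremum of $|\langle m,y\rangle|$ over the points of $\mathcal Z$ with $|m|\le t$.
Choose a definable curve in $\mathcal Z$ with $|m(t)|\le t$ and $|\langle m(t),y(t)\rangle|\ge\omega(t)/2$.
For small $t$ we get $\omega(t)\le4\int_0^t\sigma|y'(\sigma)|\,d\sigma$.
The curve $y$ has finite length, so
\begin{equation}\label{E:KL}
\int_0^1\omega(t)\,t^{-2}\,dt<\infty .
\end{equation}
Since $\omega$ is non-decreasing, this implies $\omega(t)=o(t)$.

\smallskip\noindent\emph{Step 4. Summation.}
Let $j$ be large and let $\varphi(j)$ be close to $\varphi_0$.
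Put $\nu_j=\nu(j)$, $e_j=(\nu_j-\nu_{j+1})^{1/2}$, and
\[
\psi(s)=e^{\Theta s}\,u(e^{-j-s}\,\cdot)\big/\|u(e^{-j}\,\cdot)\| .
\]
Take $f$ as in Step~2 with $a=\Pi\psi(0)$.
By~\eqref{E:mono}, inequality~\eqref{E:var} holds with $\varepsilon=C(e_j+\nu_j)$ and $\eta\le Ce^{-2j}\le C\varepsilon^2$.
We also have $\|d\|\ge\delta-\varepsilon$ for all $s$.
From $J_a(f)\le J_a(\psi(s))$ we get
\[
W(\psi(s))-W(f)\ge\kappa|\Pi\psi(s)-\Pi f|^2+2\kappa|y-a|^2-C\varepsilon^2 .
\]
Insert this in~\eqref{E:var}, and apply~\eqref{E:coercive} with $e=\psi(s)-f$ on $K$.
The result is
\[
t_0(\delta^2+|m|^2)\le C(t_0\varepsilon\delta+t_0^2\delta^2+\varepsilon^2).
\]
Fixing a small $t_0$, we find $\delta+|m|\le C\varepsilon$.
Since $W(d)\ge-\Lambda\delta^2$, a second use of~\eqref{E:var} gives $W(\psi(s))\le W(f)+C\varepsilon^2$ for some $s$.

Comparing $u$ with the homogeneous extension of degree $\Theta$ of this slice, we get
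\[
\nu_{j+1}\le C\max\{W(\psi(s)),0\}+Ce^{-2j}\le C\omega(C\varepsilon)+C\varepsilon^2 .
\]
The right hand side is $o(e_j+\nu_j)$, so $\nu_j\le Ce_j$.
Therefore $\nu_j\le\hat\omega(e_j)$ for a fixed non-decreasing function $\hat\omega$ satisfying~\eqref{E:KL}.

Consider those $j$ as above for which $2^{-l-1}<e_j\le2^{-l}$.
Each has $\nu_j\le\hat\omega(2^{-l})$, so their $e_j^2$ add up to at most $\hat\omega(2^{-l})$.
Hence their $e_j$ add up to at most $2^{l+1}\hat\omega(2^{-l})$, which is summable in $l$.
By~\eqref{E:mono}, $e_j$ bounds the length of $\varphi$ on $[j,j+1]$.
So if $\varphi$ comes very close to $\varphi_0$ at a large time, it stays close afterwards and has finite length.
Thus it converges to $\varphi_0$.
\end{proof}

\section{Blow up sets}\label{S:blowup}

We first describe $Z$ near the points of order less than two.
For a Euclidean domain the next lemma is essentially the regularity theorem of~\cite{OV}.

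\begin{lem}\label{L:tripod}
Let $u$ be a harmonic map from $B_1$ to a star.
If the metric is sufficiently close to the Euclidean one and $u$ is sufficiently $L^2$-close to $Y$, then $Z\cap B_{1/2}$ is a $C^{1,\alpha}$ arc which is $C^1$-close to the axis, and its points have order $\frac32$.
\end{lem}
\begin{proof}
Let $\mathcal Y$ be the six-dimensional family obtained from $Y$ by rigid motions and positive multiples.
The exponents of $Y$ are $\frac12$ (twice), $\frac32$ (four times), and then at least $\frac52$.
The first six homogeneous sections span the tangent space of $\mathcal Y$.

There is therefore a small $\theta>0$ with the following property.
Let $u$ be harmonic for the Euclidean metric.
Let $Y_1\in\mathcal Y$ have amplitude near one and axis meeting $B_\theta$, and let $e=\|d(u,Y_1)\|_1$ be small enough.
Then some $Y_2\in\mathcal Y$ within distance $Ce$ of $Y_1$ satisfies
\[
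\theta^{-3/2}\|d(u,Y_2)\|_\theta\le\theta^{1/2}e .
\]
Indeed, for a sequence of counterexamples with $e\to0$ take the limit $w$ of Lemma~\ref{L:lin}, and choose $Y_2$ to cancel its first six components.
What remains of $w$ is $O(\theta^{5/2})$ on $B_\theta$, and this contradicts the failure of the estimate.

For a general metric use normal coordinates at $x\in Z$.
By \ref{H1} and the Poincar\'e inequality, replacing $u$ on $B_r(x)$ by the Euclidean harmonic map with the same boundary values changes it by a small multiple of $r$, relative to its size.
Since $\ord(u,x)\ge\frac32$, semicontinuity forces the axis of each good approximation to pass close to $x$.
So the estimate can be iterated.

We obtain $Y_x\in\mathcal Y$, with axis through $x$, such that $\|d(u,Y_x)\|_r\le\epsilon r^{3/2+\alpha}$ for all small $r$, where $\epsilon$ is small and $\alpha>0$.
Comparing $Y_x$ and $Y_{x'}$ at the scale $|x-x'|$, we see that $x'$ lies within $C\epsilon|x-x'|^{1+\alpha}$ of the axis of $Y_x$, and that the two axes make an angle at most $C\epsilon|x-x'|^\alpha$.
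So $Z$ is contained in a $C^{1,\alpha}$ graph over the axis of $Y$.
Each normal disc meets $Z$, because $\cI$ is non-trivial on its boundary.
\end{proof}

The next lemma says that under suitable perturbations a point of high order can survive only by moving far.

\begin{lem}\label{L:move}
Let $u=u_g$ have order $\Theta>1$ at $x_0$, and put $p=u(x_0)$.
Let $\gamma\in(0,\Theta)$ not be an exponent of the tangent cone.
There is $r_0>0$ such that the following holds for $r_1\le r_0$.
Let $V$ be a finite-dimensional space of tensors supported off $Z\cup B_{2r_1}(x_0)$, such that on balls centred at $x_0$
\begin{equation}\label{E:slow}
\|w_\tau\|_{r_1/2}>2^{-\gamma}\|w_\tau\|_{r_1}\qquad\text{for all }\tau\in V\setminus\{0\}.
\end{equation}
Then there is $c>0$ such that, for all $\tau\in V$ with $|\tau|\le c$,
\[
u_{g+\tau}(x)=p\ \text{ and }\ \ord(u_{g+\tau},x)\ge\Theta-c\qquad\Longrightarrow\qquad\dist(x,x_0)^{\Theta-\gamma}\ge c|\tau| .
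\]
\end{lem}
\begin{proof}
Put $h(r)=\|d(u,p)\|_r$.
By \ref{H2} we have $h(r)\le Cr^\Theta$ and $h(2r)\le Ch(r)$.
For a second harmonic map $u'$ on $B_r(x_0)$ put $\delta(r)=\|d(u,u')\|_r$.
There are $\eta,r_0>0$ such that for $r\le r_0$
\begin{equation}\label{E:three}
\delta(r)\le\eta h(r)\ \text{ and }\ \delta(r/2)\ge2^{-\gamma}\delta(r)\qquad\Longrightarrow\qquad\delta(r/4)\ge2^{-\gamma}\delta(r/2).
\end{equation}
Otherwise Proposition~\ref{P:unique} and Lemma~\ref{L:lin} give a non-zero harmonic section $w$ on the tangent cone with $\|w\|_1\le2^\gamma\|w\|_{1/2}$ and $\|w\|_{1/4}\le2^{-\gamma}\|w\|_{1/2}$.
Since $\|w\|_r^2=\sum a_j^2r^{2\lambda_j}$, the Cauchy--Schwarz inequality forces $w$ to be homogeneous of degree $\gamma$, which is excluded.

Take $u'=u_{g+\tau}$ with $\tau\neq0$ small.
By Lemma~\ref{L:diff} and~\eqref{E:slow}, we have $\delta(r_1/2)\ge2^{-\gamma}\delta(r_1)$, and $\delta(r_1)$ is comparable to $|\tau|$.
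Apply~\eqref{E:three} to the radii $2^{-i}r_1$, down to the first radius $\rho$ with $\delta(\rho)>\eta h(\rho)$.
Such a radius exists because $\gamma<\Theta$, and $\rho\to0$ as $\tau\to0$.
We obtain $\delta(\rho)\le Ch(\rho)$ and
\begin{equation}\label{E:growth}
\delta(R\rho)\le R^\gamma\delta(\rho)\qquad\text{for }R=2^i\le r_1/\rho .
\end{equation}
The choice $R=r_1/\rho$ gives $|\tau|\le C\rho^{\Theta-\gamma}$.

If the lemma fails, there are thus $\tau_k\to0$ and points $x_k$ with $u_{g+\tau_k}(x_k)=p$, of order at least $\Theta-o(1)$, such that $\dist(x_k,x_0)/\rho_k\to0$.
Rescale the domain by $\rho_k$ and the tree by $h(\rho_k)$.
Then $u$ converges to its tangent cone $C$, and $u_{g+\tau_k}$ subconverges to a harmonic map $C'\ne C$ on $\R^3$.
We have $C'(0)=C(0)$ and $\ord(C',0)\ge\Theta$, while $d(C,C')=O(|x|^\gamma)$ at infinity by~\eqref{E:growth}.

So the frequency of $C'$ is identically $\Theta$, and $C'$ is homogeneous.
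Along each ray, $C$ and $C'$ trace geodesics from the same point, with speeds that are constant in the parameter $|x|^\Theta$.
By convexity $d(C,C')/|x|^\Theta$ is non-decreasing along the ray.
It tends to zero at infinity, so $C=C'$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:main}}]
Call a metric \emph{good} if each zero of order at least two is ordinary and non-degenerate.

\smallskip\noindent\emph{A good metric has the required properties.}
At a zero of order less than two, the tangent cone is unique and is described by Proposition~\ref{P:cones}(i).
If it is $Y$, apply Lemma~\ref{L:tripod}.
Otherwise it has four singular rays, and it is close to a multiple of $Y$ in small balls centred on these rays.
Apply Lemma~\ref{L:tripod} in such balls on each small dyadic annulus.
Together with semicontinuity of the order away from the rays, this shows that $Z$ consists locally of four $C^1$ arcs tangent to the rays, whose other points have order $\frac32$.
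Vertices and non-degenerate ordinary zeros are isolated, so by compactness they are finite in number.

\smallskip\noindent\emph{The set of good metrics is open.}
Let $g$ be good and let $g'$ be close to it.
By Lemma~\ref{L:diff} and \ref{H2}, the points of order at least two for $g'$ lie in small balls about the ordinary zeros of $u_g$.
Such a ball is mapped by $u_g$ into the interior of a geodesic, and its boundary consists of points of order one.
As in Lemma~\ref{L:lin}, $u_{g'}$ maps the boundary into the same geodesic.
By \ref{H1} it maps the whole ball there.
So on the ball $u_{g'}$ is a harmonic function close to $u_g$, and its only critical point is non-degenerate.

\smallskip\noindent\emph{The set of good metrics is dense.}
Fix $g$.
Choose tensors $h_1,h_2,\dots$ such that, for each ball of a countable basis of $M$, those supported in it span a dense subspace of the tensors supported there.
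Scale them so that all the metrics
\[
g_t=g+\sum t_jh_j,\qquad t\in[-1,1]^{\mathbb N},
\]
lie in a prescribed $C^\infty$ neighbourhood of $g$.
Put $u_t=u_{g_t}$.
We show that $g_t$ is good for almost every $t$ with respect to the product probability measure.
Call a subspace of parameters \emph{rational} if it is spanned by finitely supported rational vectors.

First let $u_t$ have order $\Theta\ge2$ at $x$, and let $p=u_t(x)$ be a branch point of $T$.
By Proposition~\ref{P:cones}(ii) we can choose $\gamma_3\in(\lambda_3,\Theta)$ and $\gamma_4\in(\lambda_4,\Theta)$, which are not exponents, such that $\beta_3=\Theta-\gamma_3$ and $\beta_4=\Theta-\gamma_4$ are rational and
\begin{equation}\label{E:three-plus}
3\beta_3+\beta_4>3 .
\end{equation}
Take the first four homogeneous sections on the tangent cone, and cut them off near the singular rays.
For small $r_1$, transplant them to $B_{2r_1}(x)$ and replace them by the harmonic sections with the same boundary values.
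These are bounded by the maximum principle, and the rays have zero capacity.
So after rescaling they are as close in $L^2$ to the original four sections as we wish.

By Lemma~\ref{L:runge} we can approximate them in turn by Jacobi fields.
This yields rational subspaces $V_3\subset V_4$, of dimensions three and four, such that $V_i$ satisfies~\eqref{E:slow} with $\gamma_i$.
By Lemma~\ref{L:move} there are rational numbers $\theta$ and $c>0$ such that $(x,t)$ belongs to the closed set
\[
A=\{(x',t')\mid u_{t'}(x')=p,\ \ord(u_{t'},x')\ge\theta\}
\]
and, for $i=3,4$,
\begin{equation}\label{E:holder}
(x',t+\tau)\in A,\quad\tau\in V_i,\quad|\tau|\le c\qquad\Longrightarrow\qquad c|\tau|\le\dist_g(x,x')^{\beta_i}.
\end{equation}

There are only countably many choices of $(p,\theta,c,\beta_3,\beta_4,V_3,V_4)$.
For each, the points of $A$ satisfying~\eqref{E:holder} form a Borel set $E$.
Its projection to the parameter space is analytic, hence measurable.
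Restrict $t$ to a cube of diameter $c$ in a translate of $V_4$, and restrict $x$ to a ball of radius $r$.
By~\eqref{E:holder}, the projection of this part of $E$ has diameter $O(r^{\beta_4})$, and its slices parallel to $V_3$ have diameter $O(r^{\beta_3})$.
So its four-dimensional measure is $O(r^{3\beta_3+\beta_4})$.

A compact subset of $\widetilde M$ is covered by $O(r^{-3})$ such balls.
Letting $r\to0$ and using~\eqref{E:three-plus} and Fubini's theorem, we see that the projection of $E$ is a null set.
By \ref{H3}, for almost every $t$ all zeros of order at least two are therefore ordinary.

It remains to exclude degenerate ordinary zeros.
Near such a zero $x$, the map $u_t$ sends a ball $B$ into a geodesic $\ell$, and both can be taken from fixed countable families.
Fix $B$ and $\ell$, and consider only those parameters for which $u_t(B)\subset\ell$.
By Lemma~\ref{L:runge} there is a rational three-dimensional $V$ on which $\tau\mapsto\nabla w_\tau(x)$ is an isomorphism.
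If $x'$ is a nearby zero for the parameter $t+\tau$ with $\tau\in V$, then Lemma~\ref{L:diff} gives
\[
0=\nabla^2u_t(x)\,(x'-x)+\nabla w_\tau(x)+o(|x'-x|+|\tau|).
\]
So the degenerate pairs $(x,t)$ fall into countably many Borel sets with the following property.
On each translate of the corresponding $V$, the parameter $t$ is locally a Lipschitz function of $x$, and its differential has rank at most two.
By the area formula and Fubini's theorem these parameters form a null set.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:vertex}}]
Suppose that $Z(g)$ lies in a link $L$.
Let $X\subset M$ be the image of the set of points which $u_g$ maps to vertices of $T$.
By \ref{H3}, $X\setminus L$ is a smooth surface.
Cover $M$ by three open sets: a tubular neighbourhood $U_0$ of $L$, the set $U_1=M\setminus X$, and a tubular neighbourhood $U_2$ of $X\setminus L$.

The components of $U_0$ have cyclic fundamental groups.
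A lift of a component of $U_1$ is mapped into an open edge, so the image of its fundamental group in $\pi_1(M)$ preserves this edge and is amenable.
The normal double cover of each component of $X\setminus L$ can be pushed into $U_1$, so the components of $U_2$ also have amenable images.

By Gromov's vanishing theorem~\cite{Gr}, a closed oriented three-manifold with an open cover of multiplicity at most three by such sets has zero simplicial volume.
This is a contradiction.
Finally, a graph without vertices together with finitely many points lies in a link.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{C:example}}]
The $\frac12$-surgery $M_1$ on the figure-eight knot is a hyperbolic homology sphere, so $\|M\|>0$.
We first find a faithful representation $\rho\colon\pi_1(M_1)\to\PSL(2,\R)$.

Lift the holonomy of $M_1$ to $\SL(2,\C)$, and let $\mu$ and $l$ be corresponding eigenvalues of the meridian and the longitude.
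Then $\mu l^2=1$ and $l\ne\pm1$.
The $A$-polynomial of the knot~\cite{CCGLS} gives
\[
l+l^{-1}=\mu^4-\mu^2-2-\mu^{-2}+\mu^{-4}.
\]
It follows that $y=l+l^{-1}$ is a root of
\[
y^7-2y^6-4y^5+8y^4+3y^3-6y^2-1 .
\]
This polynomial is irreducible, since it reduces modulo two to the irreducible $y^7+y^3+1$.
It takes the value $-1$ at $y=2$, so it has a real root greater than two.

Applying an automorphism of $\C$ to the holonomy, we get a faithful representation with $l>1$ and $\mu$ real.
For given $\mu$ the knot group has at most two irreducible characters, and their longitudinal eigenvalues are $l$ and $l^{-1}$.
So the character equals its complex conjugate.
It takes a value greater than two, hence it comes from $\SL(2,\R)$.
This gives $\rho$.

Conjugate $\rho$ so that no non-trivial element fixes $0$ or $\infty$.
As in~\cite{H}, consider the representations $(\rho,A_k\rho A_k^{-1})$ of $\pi_1(M)=\pi_1(M_1)*\pi_1(M_1)$, where $A_k=\operatorname{diag}(e^k,e^{-k})$.
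They are irreducible, so by~\cite{H} they correspond to monopoles with two spinors for every metric.

The off-diagonal entries of the non-trivial elements of the image of $\rho$ are non-zero.
So a cyclically reduced word with $2n$ syllables has trace asymptotic to a non-zero multiple of $e^{4nk}$.
The limiting length function is therefore that of the Bass--Serre tree of the free product, and it determines the minimal tree~\cite{CM}.
The edge stabilizers of this tree are trivial, and Theorem~\ref{T:vertex} applies.
\end{proof}

\appendix
\section{A definability property of $G$}

This appendix supplies the fact used in Step~3 of the proof of Proposition~\ref{P:unique}.
The points of $P$ may be arbitrarily close to each other, so we cut the sphere along circles and treat thin annuli by layer potentials.
That method of describing small holes by analytic functions is due to Lanza de Cristoforis~\cite{La}.

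\begin{lem}\label{L:definable}
Fix the number of points of $P$ in each disc $\frac12D_l$.
Then the matrix $G(P)$ in~\eqref{E:G} is a definable function of $P$.
\end{lem}
\begin{proof}
Call a family of bounded operators between fixed Hilbert spaces \emph{admissible} if, on each set of a finite definable partition of the parameter set, it has the form
\[
A(P)=A_0+F(\beta(P))+\sum_{i=1}^Nc_i(P)\,v_i(\beta(P))\otimes v_i'(\beta(P)).
\]
Here $A_0$ is a fixed operator, the $c_i$ are definable functions, and $\beta$ is a bounded definable map to some $\R^n$.
The compact operator $F$ and the vectors $v_i,v_i'$ are required to be real analytic near the closure of the image of $\beta$.

Sums and products of admissible families are admissible, and their matrix coefficients are definable.
If $A_0$ and all $A(P)$ are invertible, then $A^{-1}$ is admissible too.
To see this, work near a point of the closure of the image of $\beta$, and move a finite rank approximation of $F$ into the last sum.
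Then $A_0+F$ is invertible with analytic inverse.
The Woodbury formula reduces the rest to inverting a finite matrix with definable entries.

Use a stereographic coordinate on each $D_l$.
After a finite semialgebraic partition of the configurations, we can cut $D_l$ along circles, whose centres and radii are semialgebraic in $P$, into pieces of three kinds:
\begin{enumerate}[label=(\alph*)]
\item discs with round holes, containing no point of $P$, whose shapes range over a compact family;
\item discs containing a single point of $P$, at the centre;
\item concentric annuli containing no point of $P$, with ratio of radii $r\le\frac12$.
\end{enumerate}
This follows by induction on the number of points.
If there are at least two points and their diameter is small, cut out an annulus about one of them whose inner radius is four times the diameter.
After rescaling, the diameter is bounded below.
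By compactness, finitely many fixed systems of disjoint discs then suffice to place each point in the inner half of a disc, with no disc containing all the points.

Rescale each piece to unit size.
On it the equation $(\Delta+\Lambda)h=0$ becomes $\Delta h+qh=0$ for the flat Laplacian, where
\[
q(z)=4\Lambda\varrho^2\big(1+|z_0+\varrho z|^2\big)^{-2}
\]
is small and is analytic in $(z_0,\varrho)$, including at $\varrho=0$.
Sections over a circle are periodic or antiperiodic functions of the angle $\phi$.
We claim that the Dirichlet-to-Neumann operator $H^{1/2}\to H^{-1/2}$ of each piece is admissible, with $A_0=1+|\partial_\phi|$ on each boundary circle.

For (a) and (b), pull back to a fixed domain by diffeomorphisms which depend analytically on the shape and are similarities near the boundary circles.
The resulting quadratic forms are coercive and analytic in the parameters, and the claim follows.

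For (c), pass to the double cover $z=\zeta^2$ if the monodromy is non-trivial.
The potential remains analytic, and at the end we restrict to odd data.
So we may assume the bundle is trivial.
The Dirichlet Green's function of a larger disc has the form
\[
a(x,x')\log|x-x'|+b(x,x'),
\]
where $a$ and $b$ are analytic in the points and the parameters, and $a(x,x)=-1/2\pi$~\cite[Ch.~5]{Ga}.
Represent solutions as single layer potentials on the two boundary circles, both parametrized by the unit circle.
The operator $S$ giving their boundary values is positive, hence invertible.
Its block on the inner circle has kernel
\[
a(rx,rx')\big(\log r+\log|x-x'|\big)+b(rx,rx').
\]
This is the constant $-\frac1{2\pi}\log r$ plus a kernel analytic in $r$, $r\log r$ and the parameters of $q$.
The other blocks are analytic in $r$.
So $S$ is admissible.
The operator $S'$ giving the normal derivatives, in the rescaled metric on each circle, is analytic in the same variables.
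The Dirichlet-to-Neumann operator is $S'S^{-1}$, and the claim follows.

Finally, add the Dirichlet-to-Neumann forms of all the pieces, together with the fixed one of $W+\kappa|\Pi\cdot|^2$ on the complement of the discs $D_l$.
This gives an admissible operator $\mathcal N(P)$ on the sum of the spaces $H^{1/2}$ of all the circles.
It is invertible by~\eqref{E:coercive}.
The functions $\chi_i$ are supported outside the discs, so
\[
G(P)=G_0+G_1^*\,\mathcal N(P)^{-1}G_1
\]
with $G_0$ and $G_1$ independent of $P$.
Hence $G$ is definable.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ch} J.~Chen, \emph{Perturbation and pruning of nondegenerate $\Z/2$ harmonic 1-forms}, arXiv:2508.16187.
\bibitem{CH} J.~Chen, S.~He, \emph{Examples of $\Z/2$-harmonic 1-forms}, arXiv:2609.18915.
\bibitem{CHY} J.~Chen, S.~He, D.~Yan, \emph{Calabi surgery for $\Z/2$ harmonic 1-forms}, arXiv:2607.24281.
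\bibitem{CTV} M.~Conti, S.~Terracini, G.~Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005).
\bibitem{CCGLS} D.~Cooper, M.~Culler, H.~Gillet, D.~Long, P.~Shalen, \emph{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994).
\bibitem{CM} M.~Culler, J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).
\bibitem{DDW} G.~Daskalopoulos, S.~Dostoglou, R.~Wentworth, \emph{Character varieties and harmonic maps to $\R$-trees}, Math. Res. Lett. 5 (1998).
\bibitem{DM} L.~van den Dries, C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{FR} X.~Fern\'andez-Real, X.~Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{FRS} A.~Figalli, X.~Ros-Oton, J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).
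\bibitem{Ga} P.~Garabedian, \emph{Partial differential equations}, Wiley, 1964.
\bibitem{Gr} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\bibitem{GS} M.~Gromov, R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem{H} A.~Haydys, \emph{Seiberg--Witten monopoles and flat $\PSL(2,\R)$-connections}, arXiv (2020), version of August 2022.
\bibitem{HW} A.~Haydys, T.~Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015).
\bibitem{HWZ} S.~He, R.~Wentworth, B.~Zhang, \emph{$\Z/2$ harmonic 1-forms, $\R$-trees, and the Morgan--Shalen compactification}, arXiv:2409.04956.
\bibitem{HHT} B.~Helffer, T.~Hoffmann-Ostenhof, S.~Terracini, \emph{On spectral minimal partitions: the case of the sphere}, in: Around the research of Vladimir Maz'ya III, Springer, 2010.
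\bibitem{KS1} N.~Korevaar, R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem{KS2} N.~Korevaar, R.~Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).
\bibitem{Ku} K.~Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{La} M.~Lanza de Cristoforis, \emph{Asymptotic behavior of the solutions of the Dirichlet problem for the Laplace operator in a domain with a small hole. A functional analytic approach}, Analysis 28 (2008).
\bibitem{LPZ} Y.~Li, D.~Parise, Y.~Zhang, \emph{On the regularity of branching loci for $\Z_2$-harmonic spinors}, arXiv:2611.21174.
\bibitem{OV} R.~Ognibene, B.~Velichkov, \emph{Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems}, preprint (2024).
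\bibitem{Si} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Sp} E.~Sperner, \emph{Zur Symmetrisierung von Funktionen auf Sph\"aren}, Math. Z. 134 (1973).
\bibitem{Sun} X.~Sun, \emph{Regularity of harmonic maps to trees}, Amer. J. Math. 125 (2003).
\bibitem{T1} C.~Taubes, \emph{$\PSL(2;\C)$ connections on 3-manifolds with $L^2$ bounds on curvature}, Camb. J. Math. 1 (2013); corrigendum, 3 (2015).
\bibitem{T2} C.~Taubes, \emph{The zero loci of $\Z/2$ harmonic spinors in dimension 2, 3 and 4}, arXiv:1407.6206.
\bibitem{TW} C.~Taubes, Y.~Wu, \emph{Examples of singularity models for $\Z/2$ harmonic 1-forms and spinors in dimension 3}, arXiv (2020).
\bibitem{TT} H.~Tavares, S.~Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations 45 (2012).
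\bibitem{Tay} J.~Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).
\bibitem{Zh} B.~Zhang, \emph{Rectifiability and Minkowski bounds for the zero loci of $\Z/2$ harmonic spinors in dimension 4}, Comm. Anal. Geom. 30 (2022).
\end{thebibliography}

\end{document}
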